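\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tp}{\mathsf{t}}

\begin{document}

\title{Asymptotic Stability of the Normal State for the Bogoliubov--de Gennes Equations down to the Critical Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the normal state of a Fermi gas in $\RR^3$ is asymptotically stable under the time-dependent Bogoliubov--de Gennes equations of BCS theory at every temperature $T\ge T_c$, including the critical one, and that it is unstable at every $T<T_c$. The result holds for smooth short-range potentials below the Hardy threshold with a non-degenerate critical mode. The admissible size of the localized perturbations does not shrink as $T\downarrow T_c$. The pairing field is asymptotic to a solution of the {\em linear time-dependent Ginzburg--Landau equation}, although translation-invariant data near $T_c$ are known not to relax. The linear response is operator-valued and has a diffusive pole at the critical point, which amplifies the {\em echoes} between pairs and thermal particles. We control these echoes by a Hilbert--Schmidt bound in two time variables, within an iteration in weighted $L^\infty_{k,p}$ norms.
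\end{abstract}

\tableofcontents

\section{Introduction}

In the BCS theory of superconductivity, a gas of fermions is described by a self-adjoint density matrix $\gamma$ on $L^2(\RR^3)$ and a Cooper pair wave function $\alpha(x,y)=\alpha(y,x)$, viewed as an integral operator. They evolve by the Bogoliubov--de Gennes (BdG) equations
\begin{equation}\label{BdG}
i\partial_t\Gamma=[H_\Delta,\Gamma],\qquad
\Gamma=\begin{pmatrix}\gamma&\alpha\\ \bar\alpha&1-\bar\gamma\end{pmatrix},\qquad
H_\Delta=\begin{pmatrix}\xi&\Delta\\ \bar\Delta&-\xi\end{pmatrix}.
\end{equation}
Here $\xi=-\nabla^2-\mu$, the chemical potential $\mu>0$ is fixed, and a bar conjugates the kernel. The nonlinearity enters through the {\em pairing field}
\begin{equation}\label{gap}
\Delta(x,y)=2V(x-y)\alpha(x,y),
\end{equation}
where $V$ is the two-body potential. As is customary in BCS theory, the direct and exchange terms are left out. Physical states satisfy $0\le\Gamma\le1$, and the flow preserves this constraint.

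The static theory is well developed. Hainzl, Hamza, Seiringer and Solovej \cite{HHSS} showed that there is a critical temperature $T_c$, determined by a linear operator, below which the normal state ceases to minimize the free energy. Frank, Hainzl, Seiringer and Solovej \cite{FHSS12} derived the static Ginzburg--Landau theory near $T_c$. For the dynamics, the Cauchy problem with finitely many particles was studied in \cite{HLLS,BSS}, and a low density limit in \cite{HS}.

Much less is known about large times. Since the 1960s, physicists have argued that near $T_c$ the pairing field relaxes according to a time-dependent Ginzburg--Landau (TDGL) equation \cite{AT,Schmid,GE,SRE}. The rigorous result closest to ours goes against this picture. Frank, Hainzl, Schlein and Seiringer \cite{FHSS16} considered {\em translation-invariant} solutions of \eqref{BdG} with $|T-T_c|\le h^2$, pair amplitude of order $h$, and free energy within $O(h^4)$ of that of the normal state. They proved that the modulus of the order parameter stays almost constant for all times, even above $T_c$; see also the simulations in \cite{HSey}. This leaves open whether spatially localized perturbations relax, and whether any form of the TDGL equation follows from \eqref{BdG}. We know of no asymptotic stability theorem for \eqref{BdG} at positive density, at any temperature.

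Without pairing, the stability of homogeneous Fermi gases goes back to Lewin and Sabin \cite{LS}; see \cite{CHP,CS,Hadama,BHS,You,Smith} for the Hartree equation. A small exchange term was included in \cite{CDSM} for $d\ge4$, and by Nguyen and You \cite{NY} for $d\ge3$. These works use a Penrose condition, that is, a uniform bound on the inverse of the linear response. For \eqref{BdG} this bound fails at $T_c$. In this paper, we adapt the method of \cite{NY} to the pairing field and prove relaxation uniformly up to and including that point.

\subsection{Equilibria and potentials}

The {\em normal state} $\Gamma_T$ at temperature $T>0$ is the steady solution
\[
\alpha=0,\qquad \gamma=g(-i\nabla),\qquad g(p)=\frac1{1+e^{\xi(p)/T}},\qquad \xi(p)=|p|^2-\mu .
\]
The symbol $K_T(p)=\xi(p)/\tanh(\xi(p)/2T)\ge2T$ is strictly increasing in $T$. The critical temperature of \cite{HHSS} is $T_c=\inf\{T>0:\ K_T+V\ge0\}$. We make two assumptions.
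\begin{itemize}
\item[\textbf{(H1)}] $V$ is a real radial Schwartz function with $\sup_r|r|^2|V(r)|<1/4$.
\item[\textbf{(H2)}] $T_c>0$, and zero is a simple eigenvalue of $K_{T_c}+V$ on $L^2(\RR^3)$.
\end{itemize}
The constant in (H1) is the one in Hardy's inequality. It excludes two-body bound states, and it does not involve $T$. Assumption (H2) is the non-degeneracy condition of \cite{FHSS12,FHSS16}. It holds if $\wh V\le0$ and $\wh V(0)<0$, by \cite{FHNS} and the Perron--Frobenius theorem. For example, $V=-\nu e^{-|r|^2}$ is admissible for $0<\nu<e/4$ and every $\mu>0$.

Let $\alpha_*$ be the real normalized null vector of $K_{T_c}+V$. It is radial by simplicity, and Schwartz because $\alpha_*=-K_{T_c}^{-1}V\alpha_*$. For a total momentum $k$ and a relative momentum $p$, put
\begin{equation}\label{OLM}
\Omega=|p|^2+\tfrac14|k|^2-\mu,\qquad L=1-g(p+\tfrac k2)-g(p-\tfrac k2),\qquad M=\Omega/L .
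\end{equation}
Note that $M=K_T$ at $k=0$. The Ginzburg--Landau coefficients are the following numbers, evaluated at $T=T_c$:
\begin{equation}\label{coeff}
c_0=\frac1{2i}\int\frac{K_T\,\wh\alpha_*^{\,2}}{\xi-i0}\,dp,\qquad
c_1=\frac16\int\wh\alpha_*^{\,2}\,\nabla_k^2M\big|_{k=0}\,dp,\qquad
c_2=\int\wh\alpha_*^{\,2}\,\partial_TK_T\,dp .
\end{equation}
We show in Lemma \ref{lem:coeff} that $\Re c_0$, $c_1$ and $c_2$ are positive.

\subsection{Main results}

For an operator $B$ with kernel $B(x,y)$, write
\[
\wh B(k,p)=(2\pi)^{-3}\iint e^{-ik\cdot\frac{x+y}2-ip\cdot(x-y)}B(x,y)\,dx\,dy,
\]
so that $\|B\|_{\HS}=\|\wh B\|_{L^2}$. Let $H_0$ be $H_\Delta$ with $\Delta=0$.

\begin{theorem}\label{thm:main}
Assume (H1)--(H2), and fix $T_1>T_c$ and $0<\delta<1/4$. There is $\epsilon_0>0$ with the following property. Let $T\in[T_c,T_1]$, $\gamma(0)=g(-i\nabla)+q_0$ and $\alpha(0)=\alpha_0$, with $q_0$ self-adjoint and $\alpha_0$ symmetric. Suppose that $\wh q_0,\wh\alpha_0$ and their $p$-gradients are continuous, and that
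\begin{equation}\label{data}
\epsilon:=\sum_{B\in\{q_0,\alpha_0\}}\big\|\jb{k,p}^8\big(|\wh B|+|\nabla_p\wh B|\big)\big\|_{L^\infty_{k,p}}\le\epsilon_0 .
\end{equation}
Then \eqref{BdG} has a unique solution with $\Gamma-\Gamma_T\in C([0,\infty);\HS)$. The following bounds hold for $t\ge1$, with constants independent of $T$.

(i) There is $Q_\infty\in\HS$ such that
\begin{equation}\label{scatter}
\big\|\Gamma(t)-\Gamma_T-e^{-itH_0}Q_\infty e^{itH_0}\big\|_{\HS}+\int_t^\infty\|\Delta(t')\|_{L^\infty_{x,y}}\,dt'\lesssim\epsilon\,t^{-\delta}.
\end{equation}

(ii) There is a solution $\psi$ of
\begin{equation}\label{TDGL}
c_0\,\partial_t\psi=c_1\nabla^2\psi-c_2(T-T_c)\psi
\end{equation}
such that $\Delta_{\rm GL}(t,x,y)=2\psi(t,\frac{x+y}2)\,(V\alpha_*)(x-y)$ satisfies
\begin{equation}\label{GLerror}
\Big(\frac1t\int_t^{2t}\|\Delta(t')-\Delta_{\rm GL}(t')\|_{\HS}^2\,dt'\Big)^{1/2}\lesssim\epsilon\,t^{-3/4-\delta}.
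\end{equation}
Its initial value obeys $|\wh\psi_0(k)|\lesssim\epsilon\jb k^{-8}$ and
\begin{equation}\label{psi0}
\wh\psi_0(k)=\frac1{2ic_0}\int\frac{K_{T_c}(p)\,\wh\alpha_*(p)\,\wh\alpha_0(k,p)}{\Omega-i0}\,dp+O\big(\epsilon^2\jb k^{-8}\big).
\end{equation}
\end{theorem}

Consider small multiples of fixed data for which the integral in \eqref{psi0} is nonzero at $k=0$. Then $\|\Delta_{\rm GL}(t)\|_{\HS}\sim\epsilon t^{-3/4}$ for $1\le t\le(T-T_c)^{-1}$. So \eqref{GLerror} identifies the leading term over the whole Ginzburg--Landau time scale, and for all large times when $T=T_c$.

Condition \eqref{data} allows every small perturbation with a Schwartz kernel. The proof does not use the constraint $0\le\Gamma\le1$. That constraint holds automatically for small data with $\wh q_0,\wh\alpha_0$ supported in a fixed compact set, since $0<g<1$.

The range of temperatures cannot be enlarged.

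\begin{theorem}\label{thm:unstable}
Assume (H1)--(H2), and let $0<T<T_c$.

(i) There are $c>0$ and a symmetric $\alpha_0$ with $\wh\alpha_0\in C_c^\infty$ such that the solutions with data $(q_0,\alpha(0))=(0,\epsilon\alpha_0)$ satisfy $\lim_{\epsilon\to0}\epsilon^{-1}\|\Delta(t)\|_{\HS}\ge c$, locally uniformly in $t\ge0$.

(ii) The linearized equation has an exponentially growing mode, and $\Gamma_T$ is nonlinearly unstable among Hilbert--Schmidt perturbations.
\end{theorem}

We do not derive the cubic term of the TDGL equation, which is of lower order for the data in \eqref{data}. Nor do we treat the stability of the superconducting state below $T_c$.

\subsection{Difficulties and main ideas}

Three ideas come from Nguyen and You \cite{NY}, where they serve to treat the exchange operator.
\begin{itemize}
\item At fixed $k$, an off-diagonal self-consistent operator is a family of densities labelled by $p$, and derivatives in the label fall on the interaction.
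\item The solution is estimated in weighted $L^\infty_{k,p}$ norms, and its top $p$-derivative is allowed to grow in time.
\item An echo resonance whose position depends on $p$ need not be located. It is enough to integrate its effect over the transferred mode $\ell$, as was done for the Vlasov equation in \cite{BMM}.
\end{itemize}

The first new difficulty is linear. The pair response is of order one near $T_c$, however weak $V$ is, so it cannot be absorbed as the small exchange term is in \cite{NY}. We invert it as an operator on $L^2_p$. Growing modes are excluded by the coercivity of $M+V$, which we prove along the lines of \cite{FHSS12,FHSSext}. For nonzero real frequencies, we follow Agmon \cite{Agmon} in showing that a null vector vanishes on the resonant sphere, and then apply Hardy's inequality twice. What remains is a simple pole with the symbol of \eqref{TDGL}. This pole is familiar from formal and linearized computations \cite{AT,SRE,FHSS16}.

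The second difficulty is that the pair phase is a sum of two energies. It has a stationary point in $p$, so there is no rapid phase mixing. Moreover, the pole integrates the nonlinear source in time. To use the source at all, we need it to be integrable in $t$ uniformly in $k$. We therefore measure it in $\jb t^{-a}L^2_t$ with $a>1/2$. The pole then costs a factor $|\ell|^{-1-2a}$ on the mode $\ell$ of the pairing field.

The third difficulty is the echo. A pairing mode $\ell$ acting at time $t'$ on a particle mode $k-\ell$ contributes to the mode $k$ at time $t$ with the phase
\[
-2(t-t')|p|^2-2t'(k-\ell)\cdot p .
\]
This phase is stationary at a momentum that moves with $t$, $t'$ and $\ell$. In three dimensions, the resulting kernel is square integrable in $(t,t')$, with norm $|k-\ell|^{-1/2}$. Bounds in two time variables of this kind appear in the second order analysis of \cite{LS}. The product $|k-\ell|^{-1/2}|\ell|^{-1-2a}$ is locally integrable, uniformly in $k$, exactly when $a<3/4$. The iteration thus closes for $1/2<a<3/4$.

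\subsection{Notation}

We fix $n=8$, $a=\frac12+\delta$ and $W=W(k,p)=\jb{k,p}$. The exponent $N$ in a factor $\jb\cdot^{-N}$ is arbitrarily large. Fourier transforms of functions are unitary. We identify a function of $p$ with its inverse transform, a function of $r=x-y$. Thus a function $U(r)$ acts on $L^2_p$ by convolution with $(2\pi)^{-3/2}\wh U$. We also write
\[
h^\sharp(k,p)=\sup_{|p'-p|\le1}|h(k,p')|,\qquad \wt h(z)=\int_0^\infty e^{2izt}h(t)\,dt\quad(\Im z\ge0).
\]
Let $\|h\|_{L^2_a}=\|\jb t^ah\|_{L^2(\RR_+)}$, and let $*$ be convolution on $\RR_+$. Since $a>1/2$,
\begin{equation}\label{algebra}
\int_t^\infty|h|\lesssim\jb t^{-\delta}\|h\|_{L^2_a},\qquad \|h_1*h_2\|_{L^2_a}\lesssim\|h_1\|_{L^2_a}\|h_2\|_{L^2_a}.
\end{equation}
All constants are locally uniform in $T>0$.

\section{Preliminaries}

\subsection{Perturbations}

Put $q=\gamma-g(-i\nabla)$, and let $B^\tp$ denote the transpose of $B$. Equation \eqref{BdG} becomes
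\begin{equation}\label{pert}
i\partial_tq=[\xi,q]+G,\qquad i\partial_t\alpha=\xi\alpha+\alpha\xi+\Delta-g\Delta-\Delta g-F,
\end{equation}
where
\[
G=\Delta\alpha^*-\alpha\Delta^*,\qquad F=q\Delta+(q\Delta)^\tp .
\]
The free flow is unitary on $\HS$, and the other terms are bounded linear or quadratic maps on $\HS$. Hence \eqref{pert} is locally well posed in $\HS$, with smooth dependence on the data. The symmetries $q=q^*$ and $\alpha=\alpha^\tp$ persist.

\subsection{Fourier transform}

The function $\wh B(k,p)$ is the momentum kernel of $B$ at $(p+\frac k2,p-\frac k2)$. Therefore $\wh{B^*}(k,p)=\overline{\wh B(-k,p)}$, $\wh{B^\tp}(k,p)=\wh B(k,-p)$, and
\begin{equation}\label{product}
\wh{BC}(k,p)=\int\wh B\big(k-\ell,p+\tfrac\ell2\big)\,\wh C\big(\ell,p-\tfrac{k-\ell}2\big)\,d\ell .
\end{equation}
In these variables \eqref{pert} reads
\begin{equation}\label{fourier}
i\partial_t\wh q=2k\cdot p\,\wh q+\wh G,\qquad
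i\partial_t\wh\alpha=2\Omega\wh\alpha+L\wh\Delta-\wh F,\qquad \wh\Delta=2V\wh\alpha .
\end{equation}
Factor $V=V_1V_2$ with $V_2=\jb r^{-10}$, so that $V_1$ is Schwartz. Our main unknown is
\begin{equation}\label{defu}
u=V_2\wh\alpha,\qquad\text{for which}\qquad\wh\Delta=2V_1u .
\end{equation}

\begin{remark}\label{rem:density}
For each label $p$, the function $u(t,k,p)$ is a momentum average of $\wh\alpha$ against the rapidly decaying $C^1$ weight $\wh V_2(p-\cdot)$. It behaves like a density. By a partition of unity, it suffices to estimate averages against $C^1$ functions supported in a unit ball. The second convolution, with $\wh V_1$, absorbs all $p$-derivatives of $\wh\Delta$.
\end{remark}

\subsection{Elementary lemmas}

\begin{lemma}\label{lem:weights}
Let $W_1=W(k-\ell,p+\frac\ell2)$, $W_2=W(\ell,p-\frac{k-\ell}2)$ and $W_*=\min\{W_1,W_2\}$. Then $W_1\lesssim\jb pW_*$. For $j\in\{n-1,n\}$ and $\theta,\theta'\ge0$ with $\theta+\theta'<3$,
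\begin{equation}\label{weights}
\int(W_1W_2)^{-j}\,W_*\,(1+|\ell|^{-\theta})(1+|k-\ell|^{-\theta'})\,d\ell\lesssim W^{-j}.
\end{equation}
\end{lemma}
\begin{proof}
Put $p_1=p+\frac k2$, $p_2=p-\frac k2$ and $p_3=p_2+\ell$. Then $W\sim\jb{p_1,p_2}$, $W_1\sim\jb{p_1,p_3}$ and $W_2\sim\jb{p_3,p_2}$. The first claim follows from $p_1=2p-p_2$. Since $W\lesssim\max\{W_1,W_2\}$ and $W_*\gtrsim\jb{p_3}$, we have $(W_1W_2)^{-j}W_*\lesssim W^{-j}\jb{p_3}^{1-j}$. The product of the singular factors has a uniformly bounded integral over unit balls, and $j-1>3$.
\end{proof}

\begin{lemma}\label{lem:LM}
The function $M$ is smooth and $M\sim\jb\Omega$. In particular, $L$ has the sign of $\Omega$. Moreover $|L|\le1$, $|\nabla_pL|\lesssim1$, $|\nabla_pM^{-1}|\lesssim W$, and
\begin{equation}\label{Mlower}
M\ge\tfrac12K_T(p+\tfrac k2)+\tfrac12K_T(p-\tfrac k2)\ge2T .
\end{equation}
\end{lemma}
\begin{proof}
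The bounds on $L$ are immediate from \eqref{OLM}. Put $x_\pm=\xi(p\pm\frac k2)/2T$ and $y_\pm=\tanh x_\pm$. Then
\[
L=\frac{y_++y_-}2=\frac{\sinh(\Omega/T)}{\cosh(\Omega/T)+\cosh(k\cdot p/T)} .
\]
As $|k\cdot p|\le\Omega+\mu$, this gives $M\sim\jb\Omega$. The quotient $2T/M=(y_++y_-)/(x_++x_-)$ is a divided difference of $\tanh$, so it has bounded derivatives in $x_\pm$. Finally, $\vartheta(y)=y^{-1}\operatorname{artanh}y$ is even and increasing in $|y|$, and
\[
\frac M{2T}=\frac{\vartheta(y_+)+\vartheta(y_-)}2+\frac{(y_+-y_-)(\vartheta(y_+)-\vartheta(y_-))}{2(y_++y_-)} .
\]
The last term is nonnegative, and $K_T(p\pm\frac k2)=2T\vartheta(y_\pm)$.
\end{proof}

\begin{lemma}\label{lem:coercive}
For $T\ge T_c$, the operator $M+V$ on $L^2_p$ satisfies $M+V\ge c\min\{1,|k|^2\}$. It is injective unless $k=0$ and $T=T_c$.
\end{lemma}
\begin{proof}
The essential spectrum of $K_{T_c}+V$ is $[2T_c,\infty)$. By (H2), $K_T+V\ge K_{T_c}+V\ge c(1-|\alpha_*\rangle\langle\alpha_*|)$. Conjugate by $e^{\pm ik\cdot r/2}$, which commutes with $V$, and average. The sum of the projections onto unit vectors $e_1,e_2$ has norm $1+|\jb{e_1,e_2}|$. Hence \eqref{Mlower} gives
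\[
M+V\ge\frac c2\Big(1-\Big|\int e^{ik\cdot r}\alpha_*(r)^2\,dr\Big|\Big)\gtrsim\min\{1,|k|^2\}.
\]
For $k=0$ and $T>T_c$, use $K_T>K_{T_c}$.
\end{proof}

\begin{lemma}\label{lem:Hardy}
Let $|\beta(r)|\lesssim\jb r^{-1}$, $\phi=V\beta$ and $\kappa\ge0$. Suppose that $\wh\beta$ is a function with $|\wh\beta|\le|\wh\phi|\,\big||p|^2-\kappa^2\big|^{-1}$. If $\kappa>0$, suppose also that $\wh\phi=0$ on $\{|p|=\kappa\}$. Then $\beta=0$.
\end{lemma}
\begin{proof}
For $e\in\mathbb S^2$, the function $h(\varrho)=\varrho\,\wh\phi(\varrho e)$ vanishes at $\varrho=\kappa$. The one-dimensional Hardy inequality gives
\[
\int_0^\infty\frac{|h|^2}{(\varrho-\kappa)^2}\,d\varrho\le4\int_0^\infty|h'|^2\,d\varrho=4\int_0^\infty|\partial_\varrho\wh\phi|^2\varrho^2\,d\varrho .
\]
Integrate over $e$ and then use the Hardy inequality in $\RR^3$:
\[
\|\nabla\beta\|_2\le\Big\|\frac{\wh\phi}{|p|-\kappa}\Big\|_2\le2\big\||r|V\beta\big\|_2\le4\sup_r\big(|r|^2|V|\big)\,\|\nabla\beta\|_2 .
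\]
The third quantity is finite, and the last constant is less than one by (H1).
\end{proof}

\begin{lemma}\label{lem:coeff}
The constants in \eqref{coeff} satisfy $\Re c_0>0$, $c_1>0$ and $c_2>0$.
\end{lemma}
\begin{proof}
We have $\Re c_0=\pi T_c\int\wh\alpha_*^{\,2}\,\delta(\xi)\,dp$. If this vanished, then $\wh{V\alpha_*}=-K_{T_c}\wh\alpha_*$ would vanish on $|p|=\sqrt\mu$. Since $K_{T_c}\ge|\xi|$, Lemma \ref{lem:Hardy} would give $\alpha_*=0$. Next, at $T=T_c$ we have $\jb{\alpha_*,(M+V)\alpha_*}=c_1|k|^2+o(|k|^2)$, so $c_1>0$ by Lemma \ref{lem:coercive}. Finally, $\partial_TK_T>0$.
\end{proof}

\section{Linear analysis}

In this section $k$ is fixed, and operators act on $L^2_p$. Duhamel's formula for $\wh\alpha$ gives the Volterra equation
\begin{equation}\label{volterra}
u+b*u=S,\qquad b(t)=2iV_2\,Le^{-2it\Omega}\,V_1,
\end{equation}
with the source $S=S^0+S^1$, where
\begin{equation}\label{source}
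S^0=V_2e^{-2it\Omega}\wh\alpha_0,\qquad S^1=iV_2\int_0^te^{-2i(t-t')\Omega}\wh F(t')\,dt' .
\end{equation}

\subsection{The pair dispersion operator}

The symbol of \eqref{volterra} is
\[
D(z)=1+\wt b(z)=1+V_2\frac L{\Omega-z}V_1,\qquad\Im z>0 .
\]
Put $z_k=\frac14|k|^2-\mu$ and $\kappa=\sqrt{z-z_k}$, with $\Re\kappa,\Im\kappa\ge0$. Then $\Omega-z=|p|^2-\kappa^2$. Let $D_\infty=1+V_2(|p|^2-\kappa^2)^{-1}V_1$.

\begin{proposition}\label{prop:D}
The kernel of $b$ satisfies
\begin{equation}\label{bkernel}
\|b(\cdot\,;p,p')\|_{L^2_a}\lesssim\jb p^{-1/2}\jb{p-p'}^{-N}.
\end{equation}
The operator $D-1$ is compact and holomorphic in $\Im z>0$. It extends to a $C^4$ function of $(\kappa,k,T)$ up to $\Im z=0$. Uniformly in $k$,
\begin{equation}\label{Dbounds}
\|\partial_\kappa D\|\lesssim1,\qquad\|D-1\|\lesssim\jb\kappa^{-1},\qquad\|D-D_\infty\|\lesssim\jb k^{-1/2}.
\end{equation}
\end{proposition}
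\begin{proof}
Up to a constant, $b(t;p,p')$ is the integral of $e^{-2it\Omega}\,\wh V_2(p-\cdot)\,L\,\wh V_1(\cdot-p')$. So \eqref{bkernel} follows from Remark \ref{rem:density} and \eqref{A1}. The part of $b$ containing $L-1$ has the further factor $\sum_\pm\jb{p\pm k/2}^{-N}$. Its kernel is thus bounded in $L^1_t$ by $\jb k^{-1/2}\jb{p-p'}^{-N}$, and Schur's test gives the last bound in \eqref{Dbounds}.

In the variable $r$, the operator $(|p|^2-\kappa^2)^{-1}$ is convolution with $e^{i\kappa|r|}/4\pi|r|$. The operator $1-L$ is convolution with $\cos(k\cdot r/2)$ times a Schwartz function. Hence $L(\Omega-z)^{-1}$ has a convolution kernel that is $O(|r|^{-1})$, with a bounded $\kappa$-derivative. Its derivatives in $(\kappa,k,T)$ of order at most four are $O(|r|^{-1}+\jb r^3)$. After multiplication by $V_2$ and $V_1$, all these kernels are Hilbert--Schmidt.

Finally, $L$ is bounded on $\jb r^{-1}L^2$ uniformly in $k$. The bound on $D-1$ then follows from Agmon's estimate $\|\jb r^{-1}(|p|^2-\kappa^2)^{-1}\jb r^{-1}\|\lesssim|\kappa|^{-1}$ for $|\kappa|\ge1$; see \cite{Agmon}.
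\end{proof}

\subsection{Spectral stability}

\begin{lemma}\label{lem:null}
Let $T>0$ be arbitrary. Then $D(z)$ is injective for real $z\ne0$. If $z=0$ or $\Im z>0$, its null vectors have the form $V_2\beta$ with $\beta\in H^2(\RR^3_r)$ and $L(M+V)\beta=z\beta$. The operator $D_\infty$ is injective for all $\Im z\ge0$.
\end{lemma}
\begin{proof}
Let $Dh=0$. Put $\phi=V_1h$ and $\beta=-L(\Omega-z)^{-1}\phi$. Then $h=V_2\beta$, $\phi=V\beta$ and $|\beta(r)|\lesssim\jb r^{-1}$. If $z=0$ or $\Im z>0$, the multiplier $L/(\Omega-z)$ is $O(\jb p^{-2})$. So $\beta\in H^2$ and $(\Omega+LV)\beta=z\beta$, as claimed.

Let $z\ne0$ be real. If $\kappa^2\le0$, apply Lemma \ref{lem:Hardy} with $\kappa$ replaced by $0$. If $\kappa^2>0$, note that $\jb{\phi,\beta}=\int V|\beta|^2$ is real. Therefore
\[
0=\Im\Big\langle\phi,\frac L{\Omega-z-i0}\phi\Big\rangle=\pi\int L\,|\wh\phi|^2\,\delta(\Omega-z)\,dp .
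\]
On the sphere $\Omega=z$, the function $L$ is nonzero and has the sign of $z$. Hence $\wh\phi$ vanishes there, and Lemma \ref{lem:Hardy} gives $\beta=0$.

For $D_\infty$, the same argument with $L=1$ covers all real $z$. For $\Im z>0$, use the self-adjointness of $|p|^2+V$.
\end{proof}

\begin{theorem}\label{thm:penrose}
For $\Im z\ge0$, $k\in\RR^3$ and $T\in[T_c,T_1]$, the operator $D$ is invertible except at $(z,k,T)=(0,0,T_c)$. Its inverse is uniformly bounded outside any neighbourhood of that point.
\end{theorem}
\begin{proof}
Let $\Im z>0$ and $L(M+V)\beta=z\beta$. Pairing with $(M+V)\beta$ shows that $z\jb{\beta,(M+V)\beta}$ is real, so $\jb{\beta,(M+V)\beta}=0$. As $M+V\ge0$, we get $(M+V)\beta=0$, and then $\beta=0$. For $z=0$, a null vector has $(M+V)\beta=0$, and Lemma \ref{lem:coercive} applies. Lemma \ref{lem:null} and the Fredholm alternative now give invertibility.

By \eqref{Dbounds}, $D$ and $D_\infty$ are close to $1$ for large $\kappa$. By compactness, $D_\infty^{-1}$ is then uniformly bounded, and hence so is $D^{-1}$ for large $k$. The remaining parameters form a compact set.
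\end{proof}

We next extract the pole. Put
\begin{equation}\label{lambda}
\lambda=\frac{c_1|k|^2+c_2(T-T_c)}{c_0},\qquad\Lambda=\lambda-2iz,\qquad\mathcal N(z)=\frac\Lambda{1+\Lambda}\,D(z)^{-1}.
\end{equation}
By Lemma \ref{lem:coeff}, for $T\ge T_c$ and $\Im z\ge0$,
\begin{equation}\label{sector}
\Re\lambda\sim|\lambda|\sim|k|^2+T-T_c,\qquad\Re\Lambda\ge0,\qquad|\Lambda|\sim|z|+|\lambda| .
\end{equation}

\begin{proposition}\label{prop:pole}
Let $T\in[T_c,T_1]$. The function $\mathcal N$ is holomorphic in $\Im z>0$, continuous up to the real axis, and uniformly bounded. For real $z$,
\begin{equation}\label{Nbounds}
\|\partial_z\mathcal N(z)\|\lesssim1+|z-z_k|^{-1/2},\qquad\|\mathcal N(0)-P_*\|\lesssim|\lambda|,
\end{equation}
where $P_*h=-c_0^{-1}\jb{V_1\alpha_*,h}\,V_2\alpha_*$.
\end{proposition}
\begin{proof}
Away from $(0,0,T_c)$, this follows from Theorem \ref{thm:penrose} and \eqref{Dbounds}. Near that point $\kappa$ is close to $\sqrt\mu$, so $D$ is $C^4$ in $(z,k,T)$. It is also even in $k$.

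At the critical point, the kernel of $D$ is spanned by $V_2\alpha_*$, and that of $D^*$ by $V_1\alpha_*$. Their inner product is $-1/c_*$, where $c_*=\jb{\alpha_*,K_{T_c}\alpha_*}^{-1}>0$. So the eigenvalue $0$ is algebraically simple. It continues to an eigenvalue $E$ with Riesz projection $\Pi$, and
\[
D^{-1}=E^{-1}\Pi+R,
\]
where $E$, $\Pi$ and $R$ are $C^4$ and even in $k$. At the critical point, $\Pi=c_*c_0P_*$. By rotation invariance, $E$ is radial in $k$.

First order perturbation theory gives, at the critical point,
\[
\partial E=-c_*\Big\langle V\alpha_*,\ \partial\Big(\frac L{\Omega-z}\Big)V\alpha_*\Big\rangle\qquad\text{for }\partial=\partial_z,\ \partial_T .
\]
The formula also holds for $\partial=\nabla_k^2$, because $\nabla_kD=0$ at $k=0$. We have $V\alpha_*=-K_{T_c}\alpha_*$, and
\[
\frac L{\Omega-z}=\frac1M+\frac z{M(\Omega-z)} .
\]
Comparing with \eqref{coeff}, we find $\partial_zE=-2ic_*c_0$, $\partial_TE=c_*c_2$ and $\nabla_k^2E=6c_*c_1$. By Taylor's formula and \eqref{sector},
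\[
E=c_*c_0\Lambda+O(|\Lambda|^2),\qquad\partial_zE=c_*c_0\,\partial_z\Lambda+O(|\Lambda|).
\]
Thus $\Lambda/E=(c_*c_0)^{-1}+O(|\Lambda|)$ and $\partial_z(\Lambda/E)=O(1)$. All claims follow from $\mathcal N=(1+\Lambda)^{-1}\big((\Lambda/E)\Pi+\Lambda R\big)$.
\end{proof}

\subsection{Green function}

Given $u$, define $v$ by $\partial_tv+(1+\lambda)v=u$ and $v(0)=0$, and put $s=u-v$. Then
\begin{equation}\label{split}
u=s+v,\qquad\partial_tv+\lambda v=s,\qquad v=e^{-\lambda t}*s .
\end{equation}
If $u$ solves \eqref{volterra}, then $\wt s=\mathcal N\wt S$. The slow dynamics is contained in the explicit map $s\mapsto v$, while $s$ is as good as the source.

\begin{proposition}\label{prop:green}
Let $u$ solve \eqref{volterra} on $[0,t_*]$. Uniformly in $t_*$, $k$ and $T\in[T_c,T_1]$,
\[
\sup_pW^n\|s(\cdot,k,p)\|_{L^2_a(0,t_*)}\lesssim\sup_pW^n\|S(\cdot,k,p)\|_{L^2_a(0,t_*)} .
\]
\end{proposition}
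\begin{proof}
The map $S\mapsto s$ is causal. We may therefore extend $S$ by zero and take $t_*=\infty$. Normalize the right side to one.

First we show that $\mathcal N$ is a bounded multiplier on $L^2_a(\RR_+;L^2_p)$. It is bounded and holomorphic, so it preserves support in $t\ge0$. It remains to bound it on $H^a(\RR_z;L^2_p)$. By \eqref{Nbounds}, for $|y|\le1$,
\[
\|\mathcal N(z+y)-\mathcal N(z)\|\lesssim|y|+\min\big\{|y|^{1/2},\,|y|\,|z-z_k|^{-1/2}\big\}.
\]
Consequently
\[
\int_{|y|\le1}\frac{\|\mathcal N(z+y)-\mathcal N(z)\|^2}{|y|^{1+2a}}\,dy\lesssim1+|z-z_k|^{1-2a}.
\]
The right side belongs to $L^1+L^\infty$, and $H^a\subset L^2\cap L^\infty$. The claim follows from the difference quotient form of the $H^a$ norm.

To recover the weight, take $J=2n$ and write
\[
\mathcal N=\frac\Lambda{1+\Lambda}\sum_{j<2J}(-\wt b)^j+\wt b^{\,J}\,\mathcal N\,\wt b^{\,J}.
\]
The multiplier $\Lambda/(1+\Lambda)$ is the identity minus convolution with $e^{-(1+\lambda)t}$. By \eqref{algebra} and \eqref{bkernel}, each term of the sum preserves the bound $W^{-n}$. The kernel of $b^{*J}$ is bounded in $L^2_a$ by $\jb p^{-n}\jb{p-p'}^{-N}$. Hence $b^{*J}*S$ has norm $O(\jb k^{-n})$ in $L^2_a(\RR_+;L^2_p)$, and this remains true after applying $\mathcal N$. The last factor $b^{*J}$ gives the pointwise bound $\jb p^{-n}\jb k^{-n}\le W^{-n}$.
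\end{proof}

\section{Nonlinear analysis}

In this section $T\in[T_c,T_1]$, and $\epsilon$ is as in \eqref{data}.

\subsection{Nonlinear iterative scheme}

Let $\mathcal X$ be the space of kernels for which $\wh B$ and $\nabla_p\wh B$ are continuous and $\|W^n\wh B\|_\infty+\|W^{n-1}\nabla_p\wh B\|_\infty$ is finite. By \eqref{product} and \eqref{weights}, it is an algebra. It is preserved by $V$, $L$, adjoints and transposes, and the free flow acts on it with norm $O(\jb t)$. Picard iteration therefore gives a solution in $\mathcal X$, which persists as long as its norm stays bounded.

On an interval of existence $[0,t_*]$, define $\zeta=\zeta_s+\zeta_Q$ by
\begin{equation}\label{zeta}
\begin{aligned}
\zeta_s(t_*)&=\sup_{k,p}W^n\|s(\cdot,k,p)\|_{L^2_a(0,t_*)},\\
\zeta_Q(t_*)&=\sup_{t\le t_*}\sum_{B\in\{q,\alpha\}}\Big(\|W^n\wh B(t)\|_\infty+\jb t^{-1}\|W^{n-1}\nabla_p\wh B(t)\|_\infty\Big).
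\end{aligned}
\end{equation}
After the free phases are removed, the solution is locally Lipschitz in time with values in $\mathcal X$. Also, $W^ns$ is bounded on bounded time intervals. Hence $\zeta$ is finite and continuous, and $\zeta(0)\lesssim\epsilon$.

\begin{proposition}\label{prop:iter}
If $\zeta(t_*)\le1$, then $\zeta(t_*)\le C_0\epsilon+C_1\zeta(t_*)^2$, where $C_0$ and $C_1$ do not depend on $t_*$ or $T$.
\end{proposition}

For small $\epsilon_0$, a continuity argument then gives a global solution with $\zeta\le2C_0\epsilon$. In the rest of this section, time norms are taken on $[0,t_*]$, and $\zeta=\zeta(t_*)$.

\subsection{Nonlinear estimates}

We first collect what the bound on $s$ implies.

\begin{lemma}\label{lem:conseq}
For all $k,p$,
\begin{align}
\|u\|_{L^2_a}+\|\wh\Delta^\sharp\|_{L^2_a}+\|(\nabla_p\wh\Delta)^\sharp\|_{L^2_a}&\lesssim\zeta_s\,(1+|k|^{-1-2a})\,W^{-n},\label{ubound}\\
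\|s\|_{L^1_t}+\|v\|_{L^\infty_t}+\|\partial_tv\|_{L^1_t}&\lesssim\zeta_s\,W^{-n}.\label{vbound}
\end{align}
For $H\in\{F,G\}$ and $t\le t_*$,
\begin{equation}\label{FG}
\int_t^{t_*}\wh H^\sharp\,dt'\lesssim\zeta^2\jb t^{-\delta}W^{-n},\qquad\int_0^t(\nabla_p\wh H)^\sharp\,dt'\lesssim\zeta^2\jb t\,W^{1-n}.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{sector}, $\|e^{-\lambda t}\|_{L^2_a}\lesssim1+|k|^{-1-2a}$. The bound on $u$ follows from \eqref{split} and \eqref{algebra}. The bounds on $\wh\Delta=2V_1u$ follow by Minkowski's inequality. Next, $\|v\|_{L^\infty}\le\|s\|_{L^1}$, and $\|\lambda v\|_{L^1}\lesssim\|s\|_{L^1}$ because $|\lambda|\lesssim\Re\lambda$. This gives \eqref{vbound}.

Each term of $F$ and $G$ is a product of $\Delta$ or $\Delta^*$ with $q$, $\alpha$ or $\alpha^*$, possibly transposed. In \eqref{product}, bound the latter factor by $\zeta_Q$, and integrate the former in time by \eqref{ubound} and \eqref{algebra}. Then apply \eqref{weights} with one singular exponent equal to $1+2a<3$. Use $j=n$ for the first bound in \eqref{FG} and $j=n-1$ for the second.
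\end{proof}

\begin{proposition}\label{prop:profile}
We have $\zeta_Q\lesssim\epsilon+\zeta_s+\zeta^2$. The profile $f=e^{2itk\cdot p}\,\wh q$ satisfies, for $t\le t_*$ and $j=0,1$,
\begin{equation}\label{variation}
(\nabla_p^jf)^\sharp(0)+\int_0^t(\nabla_p^j\partial_tf)^\sharp\,dt'\lesssim(\epsilon+\zeta^2)\,\jb t^j\,W^{j-n}.
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{fourier}, $\partial_tf=-ie^{2itk\cdot p}\wh G$. A derivative of the phase costs $2t|k|\lesssim tW$. So \eqref{variation} follows from \eqref{FG}, and it implies the bounds on $\wh q$.

For $\wh\alpha$, split $\wh\Delta=\Delta^s+\Delta^v$, where $\Delta^s=2V_1s$ and $\Delta^v=2V_1v$. The term $\Delta^v$ is not integrable in time uniformly in $k$. However, it appears multiplied by $L=\Omega/M$, so we can integrate it by parts in time:
\begin{equation}\label{normalform}
\begin{aligned}
e^{2it\Omega}\wh\alpha(t)={}&\wh\alpha_0-i\int_0^te^{2it'\Omega}\big(L\Delta^s-\wh F\big)\,dt'\\
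&-\frac1{2M}\Big(e^{2it\Omega}\Delta^v(t)-\int_0^te^{2it'\Omega}\,\partial_t\Delta^v\,dt'\Big).
\end{aligned}
\end{equation}
By \eqref{vbound}, \eqref{FG} and $M\ge2T$, the right side is $O\big((\epsilon+\zeta_s+\zeta^2)W^{-n}\big)$. Now take a $p$-derivative. On a phase it costs $O(tW)$. On $L$ or $M^{-1}$ it costs $O(W)$, by Lemma \ref{lem:LM}. On $\Delta^s$ or $\Delta^v$ it falls on $\wh V_1$ and costs nothing. On $\wh F$ it is covered by \eqref{FG}. This gives the bound on $\nabla_p\wh\alpha$.
\end{proof}

\subsection{Pairing kernels and echoes}

\begin{proposition}\label{prop:source}
For all $k,p$,
\[
\|S^0\|_{L^2_a}\lesssim\epsilon\,W^{-n},\qquad\|S^1\|_{L^2_a}\lesssim(\epsilon+\zeta^2)\,\zeta_s\,W^{-n}.
\]
\end{proposition}
\begin{proof}
By Remark \ref{rem:density}, we may replace $V_2$ in \eqref{source} by integration against a function $\chi$ supported in $\{|p-p_0|\le1\}$ with $\|\chi\|_{C^1}\le1$. We must then prove the bounds with $W=W(k,p_0)$. For $S^0$ this is \eqref{A1}.

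For $S^1$ it suffices to treat $q\Delta$, since transposition changes $p$ to $-p$ and $\Omega$ is even. Put $\eta=k-\ell$. Insert $\wh q=e^{-2itk\cdot p}f$ and $\wh\Delta=2V_1u$ in \eqref{product}. Up to a constant, the quantity to be estimated is
\begin{equation}\label{echo}
\iint\int_0^t\mathcal K_{\ell,p'}(t,t')\,u(t',\ell,p')\,dt'\,dp'\,d\ell .
\end{equation}
With $I$ as in Lemma \ref{lem:osc}, the kernel satisfies
\[
|\mathcal K_{\ell,p'}(t,t')|=\big|I[m(t')](t-t',t')\big|,\qquad
m(t',p)=\chi(p)\,f\big(t',\eta,p+\tfrac\ell2\big)\,\wh V_1\big(p-\tfrac\eta2-p'\big).
\]

\subsubsection*{Bounds on the kernel.}
Let $W_1,W_2,W_*$ be as in Lemma \ref{lem:weights}, evaluated at $p_0$. Put
\[
A=(\epsilon+\zeta^2)\,W_1^{-n}\,\jb{p_0-\tfrac\eta2-p'}^{-N}.
\]
By \eqref{variation}, for $Y\ge1$ and $j=0,1$,
\[
\|\nabla^jm(0)\|_\infty+\int_0^{\min\{Y,t_*\}}\|\nabla^j\partial_tm\|_\infty\,dt\lesssim A\,(YW_1)^j .
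\]
For $t'\le\min\{Y,t_*\}$ we have $|I[m(t')]|\le|I[m(0)]|+\int_0^{\min\{Y,t_*\}}|I[\partial_tm(t'')]|\,dt''$. So Minkowski's inequality lets us apply Lemma \ref{lem:osc} to this time-dependent amplitude. From \eqref{A2} we get
\[
\|\mathcal K_{\ell,p'}\|_{L^2(0\le t'\le t\le t_*)}\lesssim A\,|\eta|^{-1/2}.
\]
Let $X\ge Y$. From \eqref{A3}, together with $|\eta|\le W_1\lesssim\jb{p_0}W_*$, we get
\[
\|\mathcal K_{\ell,p'}\|_{L^2(t-t'\ge X,\ t'\le Y)}\lesssim A\,|\eta|^{-1/2}\Big(X^{-3/4}+\frac{YW_1}{X\jb{p_0}}\Big)\lesssim A\,|\eta|^{-1/2}\,W_*\Big(\frac YX\Big)^{3/4}.
\]

\subsubsection*{Summation in time.}
Divide $[0,t_*]$ into the blocks $\{X\le1+t<2X\}$, with $X=1,2,4,\dots$ Consider the retarded integral operator with kernel $\mathcal K_{\ell,p'}$. By the last two bounds, its piece from the block $Y$ to a block $X\ge Y$ has Hilbert--Schmidt norm $O\big(A|\eta|^{-1/2}W_*(Y/X)^{3/4}\big)$. The pieces with $X<Y$ vanish. Since $a<3/4$, Schur's test shows that the operator has norm $O(A|\eta|^{-1/2}W_*)$ on $L^2_a$.

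\subsubsection*{Integration over the transferred mode.}
Insert \eqref{ubound} and integrate in $p'$. The $L^2_a$ norm of \eqref{echo} is then at most a constant times
\[
(\epsilon+\zeta^2)\,\zeta_s\int(W_1W_2)^{-n}\,W_*\,\frac{1+|\ell|^{-1-2a}}{|k-\ell|^{1/2}}\,d\ell .
\]
As $1+2a+\frac12<3$, the integral is $O(W^{-n})$ by \eqref{weights}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:iter}}

Propositions \ref{prop:green} and \ref{prop:source} give $\zeta_s\lesssim\epsilon+(\epsilon+\zeta^2)\zeta_s\lesssim\epsilon+\zeta^2$. Proposition \ref{prop:profile} then gives $\zeta_Q\lesssim\epsilon+\zeta^2$. \qed

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have a global solution, unique in $C([0,\infty);\HS)$, for which all estimates of Section 4 hold with $t_*=\infty$ and $\zeta\lesssim\epsilon$. Let $t\ge1$.

{\em Part (i).} Since $\|\Delta\|_{L^\infty_{x,y}}\lesssim\|\wh\Delta\|_{L^1_{k,p}}$, the bound on $\Delta$ follows from \eqref{ubound} and \eqref{algebra}. By \eqref{FG}, the profile $f$ has a limit $f_\infty$, and $|f(t)-f_\infty|\lesssim\epsilon^2t^{-\delta}W^{-n}$.

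Splitting $v=e^{-\lambda t}*s$ at time $t/2$ gives $|v(t)|\lesssim\epsilon(e^{-c|k|^2t}+t^{-\delta})W^{-n}$. From \eqref{split} and \eqref{sector}, we also have
\[
\int_t^\infty|\partial_tv|\lesssim|v(t)|+\int_t^\infty|s| .
\]
Hence the right side of \eqref{normalform} converges as $t\to\infty$ for $k\ne0$, with error $O\big(\epsilon(e^{-c|k|^2t}+t^{-\delta})W^{-n}\big)$. This error is $O(\epsilon t^{-\delta})$ in $L^2_{k,p}$. The two limits define $Q_\infty$, and \eqref{scatter} follows.

{\em Part (ii).} Define $\psi$ by
\[
\wh\psi_0(k)=-c_0^{-1}\jb{V_1\alpha_*,\wt S(0,k)},\qquad\wh\psi(t)=e^{-\lambda t}\wh\psi_0 .
\]
Then $\psi$ solves \eqref{TDGL}, and $P_*\wt S(0)=\wh\psi_0V_2\alpha_*$. We have $\wt{S^0}(0)=(2i)^{-1}V_2(\Omega-i0)^{-1}\wh\alpha_0$. So Proposition \ref{prop:source} gives \eqref{psi0} and the bound on $\wh\psi_0$.

Recall that $\int_0^\infty s\,dt=\mathcal N(0)\wt S(0)$. For $t'\in[t,2t]$, we therefore have
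\[
u(t')-\wh\psi(t')V_2\alpha_*=s(t')+R_1+R_2+R_3,
\]
where
\begin{align*}
R_1&=\int_{t/2}^{t'}e^{-\lambda(t'-t'')}s(t'')\,dt'',\\
R_2&=\int_0^{t/2}\big(e^{-\lambda(t'-t'')}-e^{-\lambda t'}\big)s(t'')\,dt''-e^{-\lambda t'}\int_{t/2}^\infty s\,dt'',\\
R_3&=e^{-\lambda t'}\big(\mathcal N(0)-P_*\big)\wt S(0).
\end{align*}
We show that each of the four terms is $O(\epsilon t^{-1/4-\delta})$ in $L^2([t,2t];L^2_{k,p})$. For $s$, the norm is $O(\epsilon t^{-a})$, which is smaller. For $R_1$, Young's inequality gives the bound
\[
\epsilon\,t^{-a}\,\big\|\min\{t,|k|^{-2}\}\big\|_{L^2_k}\lesssim\epsilon\,t^{1/4-a}=\epsilon\,t^{-1/4-\delta}.
\]
For $t''\le t/2$, \eqref{sector} gives $|e^{-\lambda(t'-t'')}-e^{-\lambda t'}|\lesssim(t''/t)e^{-c|k|^2t}$. Together with \eqref{algebra} and \eqref{Nbounds}, this yields
\[
\|R_2\|_{L^2_p}+\|R_3\|_{L^2_p}\lesssim\epsilon\,t^{-\delta}e^{-c|k|^2t}.
\]
The right side is $O(\epsilon t^{-3/4-\delta})$ in $L^2_k$, as required. Applying the bounded operator $2V_1$ proves \eqref{GLerror}.
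\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unstable}]
Since $T<T_c$, we have $\jb{\alpha_*,(K_T+V)\alpha_*}<0$. By approximation, there are a radial $\beta$ with $\wh\beta\in C_c^\infty$ and a constant $e_0>0$ such that $\jb{\beta,(M+V)\beta}\le-e_0$ for all small $k$.

For such $k$, let $\beta(t)$ solve the linearized equation $i\partial_t\beta=2L(M+V)\beta$ with datum $\beta$. The quantity $\jb{\beta(t),(M+V)\beta(t)}$ is conserved. By \eqref{Mlower},
\[
2T\|\beta(t)\|^2+e_0\le\|\beta(t)\|\,\|V\beta(t)\| ,
\]
and hence
\begin{equation}\label{nodecay}
\|V\beta(t)\|^2\ge8Te_0\qquad\text{for all }t\ge0 .
\end{equation}
Take $\wh\alpha_0(k,p)=\chi(k)\wh\beta(p)$, where $\chi\ne0$ is smooth and supported near $0$. As $\epsilon\to0$, the solution divided by $\epsilon$ converges in $\HS$ to the linearized solution, locally uniformly in time. This proves (i).

For (ii), let $k$ vary on a line through the origin. The compact operator $M^{-1}V$ is real-analytic in $k$, by the formula for $L$ in the proof of Lemma \ref{lem:LM}. It tends to zero as $|k|\to\infty$. By the analytic Fredholm theorem, $M+V$ is injective outside a discrete set. Fix a small $k$ outside this set. By Lemma \ref{lem:null}, $D(z)$ is invertible for all real $z$.

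Suppose that $D(z)$ were also injective on even functions for all $\Im z>0$. By \eqref{Dbounds}, $D^{-1}$ would be bounded and holomorphic on that subspace. By \eqref{volter ra:use} below, this is impossible. Indeed, the source belongs to $L^2_tL^2_p$ by \eqref{A1}, so \eqref{volterra} and Plancherel's theorem would give
\begin{equation}\label{volter ra:use}
\int_0^\infty\|V\beta(t)\|^2\,dt<\infty,
\end{equation}
which contradicts \eqref{nodecay}. So $\Omega+LV$ has an even eigenfunction with an eigenvalue $z$, $\Im z>0$. The operator $\Omega+LV$ depends on $k$ through a norm-continuous bounded perturbation. Hence $-2iz$, whose real part is positive, lies in the spectrum of the linearized generator on $\HS$.

We conclude with the theorem of Shatah and Strauss \cite{SS}. It states that the zero solution of $\partial_tw=\mathcal Aw+\mathcal F(w)$ in a Banach space is nonlinearly unstable under three conditions: $\mathcal A$ generates a $C_0$ semigroup; the spectrum of $\mathcal A$ meets $\{\Re>0\}$; and $\mathcal F$ is continuous with $\|\mathcal F(w)\|\lesssim\|w\|^2$ near zero. Equation \eqref{pert} has this form in $\HS$.
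\end{proof}

\appendix

\section{Oscillatory integral}

\begin{lemma}\label{lem:osc}
Let $m\in C^1(\RR^3)$ be supported in $\{|p-p_0|\le1\}$, let $\eta\ne0$, and put
\[
I[m](\sigma,t')=\int e^{-2i\sigma|p|^2-2it'\eta\cdot p}\,m(p)\,dp .
\]
For $1/2<a<3/4$ and $X,Y\ge1$,
\begin{align}
\|I[m](\cdot,0)\|_{L^2_a}&\lesssim\jb{p_0}^{-1/2}\|m\|_{C^1},\label{A1}\\
\|I[m]\|_{L^2(\RR^2)}&\lesssim|\eta|^{-1/2}\|m\|_{L^2},\label{A2}\\
\|I[m]\|_{L^2(\sigma\ge X,\ |t'|\le Y)}&\lesssim|\eta|^{-1/2}\Big(\frac{\|m\|_\infty}{X^{3/4}}+\frac{Y|\eta|\,\|m\|_\infty+\|\nabla m\|_\infty}{X\jb{p_0}}\Big).\label{A3}
\end{align}
\end{lemma}
\begin{proof}
Use the coordinates $E=|p|^2$ and $y=p\cdot\eta/|\eta|$, and the angle $\varphi$ around $\eta$. In three dimensions, $dp=\frac12\,dE\,dy\,d\varphi$. So $I[m]$ is the Fourier transform in $(E,y)$ of $\frac12\int m\,d\varphi$, evaluated at $(2\sigma,2|\eta|t')$. Plancherel's theorem and the Cauchy--Schwarz inequality in $\varphi$ give \eqref{A2}.

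Similarly, $I[m](\cdot,0)$ is the Fourier transform in $E$ of $\int m\,\delta(|p|^2-E)\,dp$. The measure $\delta(|p|^2-E)\,dp$ gives mass $O(\jb{p_0}^{-1})$ to the support of $m$. Hence
\begin{equation}\label{A4}
\|I[m](\cdot,0)\|_{L^2(\RR)}\lesssim\jb{p_0}^{-1/2}\|m\|_{L^2}.
\end{equation}

Now split $m=m_1+m_2$ with a smooth cutoff, where $m_1$ is supported in $|p|\le2X^{-1/2}$ and $m_2$ in $|p|\ge X^{-1/2}$. Then $\|m_1\|_2\lesssim X^{-3/4}\|m\|_\infty$. Integration by parts along $p/|p|^2$ gives
\[
I[m_2]=\frac1{4i\sigma}\Big(I\Big[\nabla\cdot\frac{p\,m_2}{|p|^2}\Big]-2it'\,I\Big[\frac{\eta\cdot p\,m_2}{|p|^2}\Big]\Big).
\]
The function $|p|^{-1}$ has $L^2$ norm $O(\jb{p_0}^{-1})$ on the support of $m$. Therefore
\[
\Big\|\nabla\cdot\frac{p\,m_2}{|p|^2}\Big\|_2\lesssim X^{1/4}\|m\|_\infty+\frac{\|\nabla m\|_\infty}{\jb{p_0}},\qquad
\Big\|\frac{\eta\cdot p\,m_2}{|p|^2}\Big\|_2\lesssim\frac{|\eta|\,\|m\|_\infty}{\jb{p_0}} .
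\]
Applying \eqref{A2} to each piece proves \eqref{A3}. Applying \eqref{A4} instead, with $t'=0$, gives
\[
\|I[m](\cdot,0)\|_{L^2(\sigma\ge X)}\lesssim\jb{p_0}^{-1/2}X^{-3/4}\|m\|_{C^1}.
\]
Summing over dyadic $X$ proves \eqref{A1}.
\end{proof}

\end{document}
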